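\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{xspace}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\kTW}{\textsf{ServerTW}\xspace}
\newcommand{\kD}{\textsf{ServerD}\xspace}
\newcommand{\FL}{\textsf{FacilityTW}\xspace}
\newcommand{\early}{\mathsf{early}}
\newcommand{\late}{\mathsf{late}}

\title{Servers and Facilities with Time Windows and Delays:\\ Lower Bounds in the Plane and on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Letting requests wait does not change the asymptotic competitive ratio of weighted paging, which remains a function of the cache size alone. We show that waiting creates a dependence on the size of the space in the simplest geometric settings.

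For the \emph{$k$-server problem with time windows} on $n$ points of the Euclidean plane, every randomized online algorithm has competitive ratio $\Omega(\sqrt{\log (n/k)})$. The bound holds although deadlines are known on arrival, and even when the offline solution may use only one server. It also holds when there are no deadlines and every request simply pays its waiting time. For \emph{facility location with time windows} we prove a lower bound of $\Omega(\sqrt{\log n})$ on $n$ points of the real line, with uniform opening costs. The same bound follows for Steiner tree with deadlines in the plane, and for multicut with deadlines on a path. Hence none of these problems has a constant-competitive algorithm.

All the bounds come from one random request process, in which time advances by unpredictable jumps, and one counting argument.
\end{abstract}

\section{Introduction}

In the $k$-server problem, requests arrive at points of a metric space and each must be visited at once by one of $k$ servers. The goal is to minimize the distance traveled. In many applications a request can wait, and the operator saves distance by collecting waiting requests along trips that have to be made anyway. In the \emph{$k$-Server with Time Windows} (\kTW) problem, a request arrives together with a deadline, and some server must visit its point between these two times. In the \emph{$k$-Server with Delay} (\kD) problem, a request instead incurs a cost that grows with its waiting time. The simplest case is \emph{linear delay}, where this cost equals the waiting time. In both problems movement is instantaneous.

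Without waiting, the competitive ratio is bounded in terms of $k$ on every metric space~\cite{KP95}. It is natural to ask whether this survives when requests can wait. On weighted stars, that is, for weighted paging, it does. Azar et al.~\cite{AGGP17} gave an $O(k)$-competitive algorithm. Gupta, Kumar and Panigrahi~\cite{GKP20} gave an $O(\log k\log n)$-competitive one for $n$ pages, and left open whether the factor $\log n$ is needed. It was recently removed~\cite{BDT26,NT26}. On general $n$-point metrics, on the other hand, the known guarantees grow with the size of the instance, already for one server~\cite{AGGP17,AT19,GKP21,Tou23}. We show that such growth is necessary even in the plane. Randomization, extra servers and the restriction to linear delay do not remove it.

\begin{theorem}[Main Results: Servers]\label{thm:server}
Let $k\ge1$ and let $n/k$ be sufficiently large. There is a set of at most $n$ points in the Euclidean plane on which every randomized online algorithm for \kTW with $k$ servers has competitive ratio $\Omega(\sqrt{\log(n/k)})$, even against the best offline solution that uses one server. The same holds for \kD with linear delay.
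\end{theorem}

Our second problem involves no movement. In \emph{Facility Location with Time Windows} (\FL), introduced by Azar and Touitou~\cite{AT19}, the algorithm may at any time pay $1$ to open a facility at a point of its choice. It may connect any pending requests to this facility, paying the distance for each, and the facility then disappears. Every request must be connected by its deadline. An $O(\log n)$-competitive algorithm is known for $n$-point metrics~\cite{AT20}. We rule out a constant ratio already in one dimension.

\begin{theorem}[Main Results: Facilities]\label{thm:facility}
For all sufficiently large $n$ there is a set of at most $n$ points on the real line on which every randomized online algorithm for \FL has competitive ratio $\Omega(\sqrt{\log n})$.
\end{theorem}

The same construction gives $\Omega(\sqrt{\log n})$ lower bounds for two network design problems with deadlines: Steiner tree in the plane, and multicut on a path with unit costs (Corollary~\ref{cor:network}). All the bounds hold against an oblivious adversary, allow an additive constant in the definition of competitiveness, and place no limit on running time.

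Our bounds are not known to be tight. For one server, and for facility location, a gap remains between $\sqrt{\log n}$ and the $O(\log n)$ upper bounds of~\cite{Tou23,AT20}.

\subsection{Our Techniques}

Gupta et al.~\cite{GKP20} point out that evicting a heavy page creates an opportunity to serve light pages, and that a good algorithm must take it. In our instances the offline solution takes opportunities at $h$ scales with each trip, whereas the online algorithm cannot tell which ones are worth taking.

\paragraph{Sharing a Trip Between Scales.}
Arrange the possible request sites in a tree of depth $h$. We place them in the plane or on the line so that one trip, or one facility, can serve all the sites on a root-to-leaf path at constant cost. On the other hand, the cost of serving several sites of the same depth is proportional to their number. An offline solution with $N$ trips can thus do $\Omega(hN)$ units of necessary work. We want each online trip to do only $O(1)$ such units in expectation.

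\paragraph{Hiding the Necessary Work.}
Serving a site is wasted effort if the site is requested again, with the same deadline, before that deadline arrives. The algorithm knows each deadline, but it does not know how much will happen before it. We let the clock nearly stand still, except for rare random \emph{alarms} during which a long stretch of time passes without new requests.

At each depth we keep $h$ pools of sites, of sizes $2,4,\dots,2^h$. A pool is requested again and again, at intervals proportional to its size, and each time an alarm for it follows with probability at most $1/h$. The offline solution serves a pool only just before the alarm that makes it due, and so has enough capacity for all the pools. An online algorithm would need about $h$ times this capacity to keep every pool served. The pools require $2^{\Theta(h)}$ children per node, so the tree has $2^{\Theta(h^2)}$ sites. This is the source of the square root.

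\paragraph{The Accounting.}
We count only requests that are followed by their pool's own alarm. A trip made before this is decided collects expected value at most $1/h$ per depth, and so $O(1)$ in total. A trip made during an alarm can collect full value, but only at the one depth to which the alarm belongs. Therefore the online cost is $\Omega(hN)$. The argument needs no induction on competitive ratios and no normal form for the algorithm's routes, which is why it tolerates arbitrary curves in the plane and additional servers.

\subsection{Related Work}

Azar et al.~\cite{AGGP17} introduced online service with delay and gave algorithms whose ratio is polylogarithmic in $n$ and linear in $k$. They also proved strong lower bounds for the \emph{non-clairvoyant} model, in which a deadline is revealed only when it is reached. Those bounds do not apply to the clairvoyant model studied here. For one server the ratio was improved to $O(\log^2 n)$ in~\cite{AT19} and to $O(\log n)$ in~\cite{Tou23}. For \kTW, Gupta, Kumar and Panigrahi~\cite{GKP21} obtained a ratio polylogarithmic in $n$ and the aspect ratio. Azar and Touitou~\cite{AT20} gave a general framework for network design with deadlines or delay, which covers Steiner problems, multicut and facility location. For multi-level aggregation see~\cite{BBB16,BFNT17,ACKPZ26}; our construction gives no lower bound for that problem.

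The closest lower bounds in the published literature concern general set systems. Azar, Chiplunkar, Kutten and Touitou~\cite{ACKT20} proved a square-root-logarithmic lower bound for set cover with delay. Touitou~\cite{Tou21} proved nearly logarithmic bounds for set cover with deadlines, and transferred them to node-weighted and directed Steiner tree, which can encode set cover. We take from these works the idea of nesting time scales so that the offline solution serves long-lived requests for free. Our geometric layouts follow classical lower bounds for problems without waiting. Rows of points at geometrically decreasing spacings appear in the online Steiner tree bound of Alon and Azar~\cite{AA93}. Request multiplicities that grow as distances shrink appear in the online facility location bound of Fotakis~\cite{Fot08}.

\paragraph{Paper Outline.}
Section~\ref{sec:process} describes the random request process and proves its properties, without reference to a metric. Section~\ref{sec:plane} applies it to \kTW, and Section~\ref{sec:facility} to facility location and network design. Section~\ref{sec:delay} treats linear delay.

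\section{The Alarm Process}\label{sec:process}

Fix an integer $h\ge 2$, and set
\[
M:=16\cdot 2^h,\qquad N:=M^h .
\]
We write $[m]=\{1,\dots,m\}$.

\subsection{A Single Epoch}

An \emph{epoch} is a sequence of $M$ \emph{slots}. For each \emph{class} $i\in[h]$, divide the slots into consecutive \emph{blocks} of $16\cdot2^i$ slots. The blocks of all classes form a laminar family. The epoch uses \emph{options} $1,2,3,\dots$, all initially unused. At any moment, class $i$ either holds a \emph{pool} of $2^i$ options or holds no pool; initially no class holds one.

An \emph{alarm of class $i$} has \emph{weight} $2^{i+1}$. It \emph{retires} the current pools of the classes $1,\dots,i$, and their options are never used again in this epoch. An alarm therefore retires fewer options than its weight. The epoch runs as follows.

\begin{enumerate}
\item Before a slot, go through the blocks that begin with it, in increasing order of class. For a block of class $i$, if the class holds no pool, give it the first $2^i$ unused options. Then issue a \emph{batch} consisting of all options in the pool of class $i$. Each block thus has exactly one batch.
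\item After a slot, go through the blocks that end with it, in increasing order of class. The \emph{load} of such a block is the total weight of the alarms raised by blocks properly contained in it. If the block has class $i$ and load at most $8\cdot2^i$, toss an independent coin that succeeds with probability $1/h$. On success, the block raises an alarm of class $i$, and its batch is called \emph{marked}.
\item After step 2 for the last slot, raise a \emph{closing alarm} of class $h$. It marks no batch and belongs to no block.
\end{enumerate}

Every pool is eventually retired, and this happens at the end of a block of its own class. Call that block the \emph{final block} of each option in the pool. The first lemma says that one option per slot is enough capacity for a solution that knows the coins.

\begin{lemma}[Capacity]\label{lem:capacity}
For every outcome of the coins, only options in $[M]$ are used. Moreover, there is a bijection from $[M]$ to the slots that maps every used option into its final block.
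\end{lemma}
\begin{proof}
Let $B$ be a block of class $i$. We first show by induction on $i$ that the alarms raised by blocks contained in $B$, including $B$, have total weight at most $10\cdot2^i$. If $B$ raises an alarm, the total is at most $8\cdot2^i+2^{i+1}$. If it does not, the total is zero for $i=1$. For $i>1$ it is at most $2\cdot10\cdot2^{i-1}$, by induction applied to the two halves of $B$.

Now count the options whose final block is contained in $B$. At most $10\cdot2^i$ of them are retired by the alarms just considered. The others are retired by the alarm of a larger block or by the closing alarm. This can only happen at the end of $B$, when the pools of classes $1,\dots,i$ contain fewer than $2^{i+1}$ options. So the count is at most $12\cdot2^i\le|B|$.

Taking $B$ to be the whole epoch proves the first statement. Since any union of blocks is a disjoint union of blocks, the same count verifies Hall's condition for matching each used option to a slot of its final block. Match the unused options in $[M]$ to the remaining slots arbitrarily.
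\end{proof}

The second lemma says that the load rule does not suppress too many alarms.

\begin{lemma}\label{lem:marked-one}
The expected total size of the marked batches of an epoch is at least $3M/64$.
\end{lemma}
\begin{proof}
A block of class $i$ contains $2^{i-i'}$ blocks of each class $i'<i$, and each of these raises an alarm with probability at most $1/h$. Its expected load is therefore at most
\[
\sum_{i'<i}2^{i-i'}\cdot\frac1h\cdot2^{i'+1}\le 2^{i+1}.
\]
By Markov's inequality its coin is tossed with probability at least $3/4$, so its batch is marked with probability at least $3/(4h)$. The batches of one class have total size $M/16$, and there are $h$ classes.
\end{proof}

\subsection{Nesting the Epochs}

A \emph{level-$0$ epoch} is a single \emph{step}. For $j\in[h]$, a \emph{level-$j$ epoch} is an epoch as above in which each slot is a complete level-$(j-1)$ epoch. Every epoch has its own options, pools and coins. The \emph{alarm process} is one level-$h$ epoch. It contains $N$ steps, and $M^{h-j}$ epochs of level $j$.

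A \emph{site of level $j$} is a tuple $(o_1,\dots,o_j)\in[M]^j$. A batch issued by a level-$j$ epoch \emph{demands} every level-$j$ site whose last coordinate is an option of the batch. A \emph{demand} is a pair consisting of a batch and a site that it demands, and it is marked if the batch is. Each option accounts for $M^{j-1}$ sites, so Lemma~\ref{lem:marked-one} gives at least $M^{h-j}\cdot M^{j-1}\cdot3M/64$ marked demands of level $j$ in expectation. Summing over the levels,
\begin{equation}\label{eq:marked}
\E[\text{number of marked demands}]\ \ge\ \frac{3hN}{64}.
\end{equation}

An epoch has fewer than $M/16$ blocks, and there are at most $2M^{h-1}$ epochs of positive level. Hence there are at most $N/8$ batches. The total number of \emph{operations}, meaning steps, batches and alarms, is at most $2N$.

\paragraph{The Clock.}
Batches and alarms of class $i$ in a level-$j$ epoch have \emph{rank} $\rho=(j-1)h+i$. Let $G\ge4N$ be an integer. A clock starts at $0$, and the operations move it as follows.
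\begin{itemize}
\item A step advances the clock by $1$, and takes place at the new time.
\item A batch $b$ of rank $\rho$ advances the clock by $1$, and is released at the new time $r_b$. Its deadline $e_b$ is the first multiple of $G^\rho$ after $r_b$.
\item An alarm of rank $\rho$ lasts until the first multiple of $G^\rho$ strictly after the current time. Nothing is released during it.
\end{itemize}

\begin{claim}\label{cl:clock}
Let $b$ be a batch of rank $\rho$, and let $a$ be the time at which the alarm that retires its pool begins. Then
\[
a-r_b\le 2NG^{\rho-1}\qquad\text{and}\qquad e_b-a\ge G^\rho/2 .
\]
If $b$ is marked, this alarm is the one raised by the block of $b$, and it ends at time $e_b$.
\end{claim}
\begin{proof}
The closing alarm of an epoch precedes any later alarm of a higher level. So the retiring alarm is the first alarm of rank at least $\rho$ after $b$ is issued. At the end of the previous such alarm, or at the start of the process, the clock was a multiple $qG^\rho$. Each operation from then until time $a$ advances the clock by at most $G^{\rho-1}$. Hence
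\[
qG^\rho<r_b\le a\le qG^\rho+2NG^{\rho-1}\le qG^\rho+G^\rho/2,
\]
and $e_b=(q+1)G^\rho$. This gives both inequalities. Finally, no alarm of rank at least $\rho$ occurs between $b$ and the coin of its block. If the coin succeeds, the resulting alarm has rank $\rho$ and ends at $(q+1)G^\rho$.
\end{proof}

\subsection{The Offline and Online Views}

Fix a bijection from Lemma~\ref{lem:capacity} for every epoch. For each $j\in[h]$, a step lies in one slot of one level-$j$ epoch; let $o_j$ be the option mapped to that slot. Call $(o_1,\dots,o_h)$ the \emph{leaf} of the step. The step \emph{covers} the $h$ sites that are nonempty prefixes of its leaf.

\begin{lemma}[Offline Schedule]\label{lem:offline}
For every demand $(b,s)$, some step covers $s$ after $b$ is released and no later than the beginning of the alarm that retires the pool of $b$. In particular, this step takes place in $[r_b,e_b]$.
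\end{lemma}
\begin{proof}
Let $s=(o_1,\dots,o_j)$. In the epoch of $b$, option $o_j$ is mapped to a slot of its final block. This is the block of $b$ or a later one, and it precedes the retiring alarm. The slot is a level-$(j-1)$ epoch. Inside it take the slot of $o_{j-1}$, inside that one the slot of $o_{j-2}$, and so on, until a step is reached. This step covers $s$. The last statement follows from Claim~\ref{cl:clock}.
\end{proof}

In each application, a demand $(b,s)$ becomes a fixed set of requests released at time $r_b$. Let $\theta_b$ be the time at which step 2 of the epoch considers the block of $b$. We call $[r_b,\theta_b]$ the \emph{early period} of $b$. If $b$ is marked, we call $(\theta_b,e_b]$ its \emph{late period}.

\begin{lemma}[Online Accounting]\label{lem:online}
The following hold.
\begin{enumerate}
\item[(a)] Two batches that demand the same site have disjoint early periods.
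\item[(b)] The late periods of all marked batches, of all levels, are pairwise disjoint.
\item[(c)] Fix a deterministic online algorithm. For each batch $b$, let $\early(b)\ge0$ be a quantity determined by $b$ and the algorithm's actions up to time $\theta_b$. Then
\[
\E\sum_{b\text{ marked}}\early(b)\ \le\ \frac1h\,\E\sum_b\early(b).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the two batches have the same level. Either they lie in different epochs, or they come from the same pool and hence from different blocks of one class. In both cases the later batch is issued after the block of the earlier one has been considered, and issuing it advances the clock.

For (b), Claim~\ref{cl:clock} shows that the late period of a marked batch is the duration of its block's alarm. Different alarms do not overlap.

For (c), the batches are indexed by the blocks, which do not depend on the coins. Fix a block with batch $b$, and condition on all coins tossed before this block is considered. This determines $b$, the time $\theta_b$, and all requests released up to $\theta_b$, since any later batch first advances the clock. It therefore determines $\early(b)$. The conditional probability that $b$ is marked is $0$ or $1/h$.
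\end{proof}

Below we bound the offline cost for every outcome, and the expected cost of every deterministic online algorithm from every initial state. Averaging over an algorithm's own random choices extends the latter bound to randomized algorithms. To overcome an additive constant, repeat the process many times with fresh coins, starting each repetition after the previous one has ended.

\section{The Lower Bound for \kTW in the Plane}\label{sec:plane}

Let $d_j:=(2hM^2)^{-j}$. Give the site $s=(o_1,\dots,o_j)$ the coordinate
\[
y(s):=\sum_{i\le j}o_i\,d_i\ \le\ \tfrac12 .
\]
We use two properties of these coordinates.
\begin{itemize}
\item[(P1)] \emph{Separation.} Distinct sites of level $j$ have coordinates at least $d_j$ apart. Indeed, the digits $o_i$ are smaller than the base $2hM^2$, so the coordinates are distinct multiples of $d_j$.
\item[(P2)] \emph{Proximity.} If a level-$j$ site $s$ is a prefix of $s'$, then $0\le y(s')-y(s)\le2Md_{j+1}=d_j/(hM)$.
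\end{itemize}

The \emph{row} of a level-$j$ site $s$ consists of the $k/d_j$ points $(x,y(s))$ with $x\in\{d_j,2d_j,\dots,k\}$. By (P1), any two points of level-$j$ rows are at distance at least $d_j$. The metric space consists of all rows and the origin, where the servers start. Its number of points is at most
\begin{equation}\label{eq:size}
1+\sum_{j\in[h]}M^j\cdot k/d_j\ \le\ k\cdot2^{O(h^2)}.
\end{equation}
For each demand $(b,s)$ we request every point in the row of $s$, with window $[r_b,e_b]$.

\begin{lemma}[Offline Cost]\label{lem:plane-opt}
A single server can serve all requests, and return to the origin, at cost at most $4kN$.
\end{lemma}
\begin{proof}
At a step with leaf $s'$, the server goes from the origin to $(0,y(s'))$, travels horizontally to $(k,y(s'))$, and returns the same way. This costs at most $2k+1$. On the way out it makes a vertical detour to each point in the rows of the $h$ covered sites. By (P2), the detours for level $j$ cost at most $(k/d_j)\cdot2d_j/(hM)\le k/h$. The step therefore costs at most $3k+1\le4k$. Shortcutting the route so that it stops only at points of the metric space does not increase the cost. All requests are served in time by Lemma~\ref{lem:offline}.
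\end{proof}

Give every request of a level-$j$ batch the \emph{value} $d_j$. Each demand then has total value $k$, and by~\eqref{eq:marked} the requests of marked batches have expected total value at least $3khN/64$. We state the next lemma for algorithms that may miss deadlines, so that it can be reused in Section~\ref{sec:delay}.

\begin{lemma}[Online Cost]\label{lem:plane-alg}
Fix a deterministic online algorithm with $k$ servers. Let $L$ be the distance it travels, and let $U$ be the total value of the requests of marked batches that it does not serve by their deadlines. Then
\[
2\,\E[L]+\E[U]\ \ge\ khN/32 .
\]
\end{lemma}
\begin{proof}
Let $\early(b)$ be the value of the requests of batch $b$ that are served in its early period. For a marked batch, define $\late(b)$ in the same way for the late period. Then
\begin{equation}\label{eq:split}
\frac{3khN}{64}\ \le\ \E\sum_{b\text{ marked}}\early(b)+\E\sum_{b\text{ marked}}\late(b)+\E[U].
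\end{equation}

Consider the late period of a marked batch of level $j$. A server that travels distance $\ell$ during it visits at most $\ell/d_j+1$ points of level-$j$ rows, and so collects value at most $\ell+d_j$ from this batch. The late periods are disjoint and there are at most $N/8$ batches. Hence
\begin{equation}\label{eq:late}
\sum_{b\text{ marked}}\late(b)\ \le\ L+kd_1N/8 .
\end{equation}

Now fix a level $j$. Assign each level-$j$ request that is served early to one visit that serves it during its early period. For each server, list the requests assigned to it in the order of its walk. Suppose two consecutive entries are at the same point, and the second belongs to batch $b$. They belong to different batches, so by Lemma~\ref{lem:online}(a) the first was served before time $r_b$. The second is then the first entry of batch $b$ in this list. Thus, with at most one exception per server and batch, every entry is preceded by an entry at a different point, at distance at least $d_j$. If $n_j$ is the number of level-$j$ batches, we get
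\[
\sum_{b\text{ of level }j}\early(b)\ \le\ L+kd_jn_j .
\]
Summing over the $h$ levels and applying Lemma~\ref{lem:online}(c) gives
\begin{equation}\label{eq:early}
\E\sum_{b\text{ marked}}\early(b)\ \le\ \E[L]+kd_1N/8 .
\end{equation}
Substitute~\eqref{eq:late} and~\eqref{eq:early} in~\eqref{eq:split}. Since $d_1\le1/16$, the two additive terms sum to at most $kN/64\le khN/64$, and the lemma follows.
\end{proof}

An algorithm for \kTW has $U=0$, so its expected cost is at least $khN/64$. Comparing with Lemma~\ref{lem:plane-opt}, its competitive ratio is at least $h/256$. By~\eqref{eq:size}, we can take $h=\Omega(\sqrt{\log(n/k)})$ while using at most $n$ points. This proves the first part of Theorem~\ref{thm:server}. The proof allows the online servers to move anywhere in the plane.

\section{Facility Location and Network Design}\label{sec:facility}

For \FL, place each site $s$ at the point $y(s)$ of the real line. For each demand $(b,s)$ of level $j$, issue $1/d_j$ requests at $y(s)$ with window $[r_b,e_b]$. Each of these requests has value $d_j$, so each demand has value $1$. The number of points and the number of requests are both $2^{O(h^2)}$.

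\begin{lemma}[Offline Cost]
All requests can be served at cost at most $2N$.
\end{lemma}
\begin{proof}
At a step with leaf $s'$, open a facility at $y(s')$ and connect to it all pending requests at the $h$ covered sites. By Lemma~\ref{lem:offline}, every request is served by its deadline, and within the epoch that issued it. The pending requests at a level-$j$ site therefore come from at most $M$ batches. By (P2), connecting them costs at most $(M/d_j)\cdot d_j/(hM)=1/h$. So each step costs at most $2$.
\end{proof}

\begin{lemma}[Online Cost]
Every deterministic online algorithm has expected cost at least $3hN/128$.
\end{lemma}
\begin{proof}
Let $F$ be the number of facilities opened, and $C$ the total connection cost. Call a level-$j$ request \emph{near} if it is connected at distance less than $d_j/2$. Any other request pays at least half its value, so these other requests have total value at most $2C$.

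Let $\early(b)$ and $\late(b)$ be the values of the near requests of $b$ connected in its early and late periods. By (P1), a facility is at distance less than $d_j/2$ from at most one level-$j$ site. By Lemma~\ref{lem:online}(a), its opening time lies in the early period of at most one batch that demands this site. A facility thus contributes at most $1$ per level to $\sum_b\early(b)$, and this sum is at most $hF$. By Lemma~\ref{lem:online}(b), the opening time lies in at most one late period, so $\sum_{b\text{ marked}}\late(b)\le F$. Now~\eqref{eq:marked} and Lemma~\ref{lem:online}(c) give
\[
\frac{3hN}{64}\ \le\ 2\,\E[C]+\frac1h\,\E[hF]+\E[F]\ =\ 2\,\E[C+F].\qedhere
\]
\end{proof}

The competitive ratio is at least $3h/256$, and we can take $h=\Omega(\sqrt{\log n})$. This proves Theorem~\ref{thm:facility}.

In network design with deadlines~\cite{AT20}, the algorithm may buy a set of edges at any time. The set satisfies pending requests at that instant and then disappears. For Steiner tree, a request is a terminal that must be connected to a fixed root. For multicut, it is a pair of vertices that must be separated by deleting the edges bought.

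\begin{corollary}\label{cor:network}
Every randomized online algorithm has competitive ratio $\Omega(\sqrt{\log n})$ for Steiner tree with deadlines on $n$ points of the Euclidean plane, and for multicut with deadlines on a path with $n$ unit-cost edges.
\end{corollary}
\begin{proof}
For Steiner tree, use the instance of Section~\ref{sec:plane} with $k=1$ and the root at the origin. Each route in Lemma~\ref{lem:plane-opt} connects the points it visits to the root, so the offline cost is at most $4N$. An online Steiner algorithm yields an online server algorithm of at most twice the cost, by walking around every tree it buys. By Lemma~\ref{lem:plane-alg}, its expected cost is at least $hN/128$.

For multicut, label the $N$ edges of a path by the level-$h$ sites in lexicographic order. The edges whose labels have a given prefix $s$ form a subpath. For a demand $(b,s)$, request the two ends of this subpath with window $[r_b,e_b]$. Offline, it suffices to cut the leaf's edge at every step, at total cost $N$. An edge cut online lies in one subpath of each level. By Lemma~\ref{lem:online}(a,b), it serves at most $h$ demands in their early periods, and at most one in a late period. By~\eqref{eq:marked} and Lemma~\ref{lem:online}(c), the expected number of cuts is at least $3hN/128$.
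\end{proof}

\section{Extension to Linear Delay}\label{sec:delay}

We now remove the deadlines from the instance of Section~\ref{sec:plane}. The time scales of the process are so far apart that a suitable delay rate acts as a deadline. The point set does not depend on $G$. Let $n$ be its size, and choose $G:=8N^2n$.

Replace every request of a batch of rank $\rho$ by $G^{h^2-\rho}$ identical requests, each accruing delay cost at the common rate $2G^{-h^2}$. After rescaling time, this rate is $1$, so we have an instance with linear delay. A visit serves all these copies together. We may therefore treat them as one request with delay rate $2G^{-\rho}$. We keep the times $e_b$ for the analysis only.

Offline, use the routes of Lemma~\ref{lem:plane-opt}. By Lemma~\ref{lem:offline} and Claim~\ref{cl:clock}, a request of rank $\rho$ waits at most $2NG^{\rho-1}$, and so pays at most $4N/G$. There are at most $Nn$ requests, counting copies once, and their total delay cost is at most $1$. The offline cost is at most $4kN+1\le5kN$.

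Online, consider a request of a batch $b$ of rank $\rho$ that is not served by time $e_b$. By Claim~\ref{cl:clock} it waits at least $G^\rho/2$, and so pays at least $1$, which exceeds its value. The algorithm's delay cost is therefore at least the quantity $U$ of Lemma~\ref{lem:plane-alg}, and its expected total cost is at least
\[
\E[L+U]\ \ge\ khN/64 .
\]
The competitive ratio is at least $h/320$. This completes the proof of Theorem~\ref{thm:server}.

This reduction does not apply to facility location with linear delay, where copying a request also multiplies its connection cost.

\end{document}
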